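\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{remark}[Th]{Remark}

\def\CA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\CD{{\mathcal D}}
\def\CH{{\mathcal H}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\CZ{{\mathcal Z}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\<{\langle}
\def\>{\rangle}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}

\title[Resonances at the maximum of the potential]{Resonances at the Maximum of the Potential\\ under Arbitrary Trapping}
\author{Claude}
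\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the poles of the resolvent of a semiclassical Schr\"odinger operator with compactly supported potential near a critical energy, with no assumption on the trapped set. At a positive maximum of the potential, and at every positive Morse critical value, we prove that there are resonances at distance $\CO(h)$ for most $h$. This establishes the semiclassical form of the modified Lax--Phillips conjecture at these energies, with the optimal bound on the width. At a Morse critical value, each resonance of the harmonic approximation either survives or is screened from the real axis by other resonances. At the maximum of an arbitrary bounded potential, we obtain a non-asymptotic comparison between the resonances and the eigenvalues of the inverted well. The proofs rest on subharmonicity with respect to a complex Planck constant.
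\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

Let $P$ be the operator
\begin{equation}\label{defP}
P=-\frac12h^2\Delta+V,\qquad h>0,
\end{equation}
on $L^2(\R^n)$, $n\geq1$, where $V$ is real, bounded and compactly supported. For $\chi\in C_0^\infty(\R^n)$ equal to $1$ near $\supp V$, the truncated resolvent $\chi(P-z)^{-1}\chi$ continues meromorphically from $\{\re z>0,\ \im z>0\}$ to $\{\re z>0\}$. Its poles, which are also those of the scattering matrix, are the resonances of $P$ (see \cite{DyZw}). The question addressed here is whether a classical equilibrium must produce such poles at distance $\CO(h)$ from its energy, whatever the rest of the dynamics may be.

\begin{Def}\sl
Suppose that $V\in C^2$, and let $p(x,\xi)=\frac12\xi^2+V(x)$. The trapped set at the energy $E>0$ is the union of the bounded trajectories of the Hamiltonian field $H_p$ in $p^{-1}(E)$. The energy $E$ is trapping if this set is not empty.
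\end{Def}

For a smooth potential and a non-trapping energy, Martinez \cite{Ma} has shown that there is no resonance within $Mh|\log h|$ of the real axis, for any $M$ and small $h$. At a trapping energy, Bony, Burq and Ramond \cite{BoBuRa} have proved that the truncated resolvent always exceeds its non-trapping size by a factor $|\log h|$. It is much harder to decide whether trapping creates poles.

For obstacles, Lax and Phillips \cite{LaPh} conjectured that trapping forces a sequence of resonances to approach the real axis. Ikawa \cite{Ik83} disproved this with two convex bodies. He then proposed the \emph{modified Lax--Phillips conjecture} \cite{Ik90}: some strip along the real axis contains infinitely many resonances. Its semiclassical form asks whether, at a trapping energy $E$, there are $h_k\to0$ and resonances $z_k\to E$ with $\im z_k=\CO(h_k)$.

The published results in this direction rely on information about the dynamics. If there are very accurate quasimodes, as at a local minimum of $V$, the theorem of Tang and Zworski \cite{TaZw} applies. A trapped set made of one hyperbolic closed orbit is treated by G\'erard and Sj\"ostrand \cite{GeSj}. For several strictly convex obstacles with the Dirichlet condition, the conjecture has been proved for small bodies by Stoyanov \cite{St} and for analytic boundaries by Chaubet and Petkov \cite{ChPe}. Schenck \cite{Sc} handles hyperbolic trapped sets under a condition on the periods. The recurring obstruction is that the contributions of different closed orbits to a trace formula may cancel; see \cite{Pe} for a recent account.

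The simplest unstable trapping occurs at a non-degenerate maximum,
\begin{equation}\label{max}
V(x)=E-\frac12\sum_{j=1}^n\lambda_j^2x_j^2+o(|x|^2).
\end{equation}
Suppose that the trapped set at the energy $E$ is \emph{reduced to the point} $(0,0)$. Alexandrova, Bony and Ramond \cite{AlBoRa} have then described the resolvent, the spectral function and the scattering matrix at real energies $E+\CO(h)$ as Fourier integral operators. Under the same hypothesis, the resonances at distance $\CO(h)$ from $E$ are
\begin{equation}\label{bt}
E-ih\sum_{j=1}^n\Big(\alpha_j+\frac12\Big)\lambda_j+o(h),\qquad\alpha\in\N^n .
\end{equation}
This is due to Briet, Combes and Duclos \cite{BrCoDu} and Sj\"ostrand \cite{Sj87} for analytic potentials, and to Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ19} for smooth ones. The picture changes completely when the trapped set is larger. The monograph \cite{BFRZ18} shows that one homoclinic curve already creates resonances with spacing $h/|\log h|$, closer to the real axis than \eqref{bt}.

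For a general trapped set, the main existence theorem is that of Sj\"ostrand \cite{Sj97}. It provides at least $ch^{-n}$ resonances in every \emph{fixed} complex neighborhood of an analytic singularity of the distribution function of $V$, for instance of $\max V$. Trace formulas in shrinking domains were later given by Bony and Sj\"ostrand \cite{BoSj} and Bony \cite{Bo}. To our knowledge, no result produces a resonance at distance $\CO(h)$ from an unstable equilibrium without a hypothesis on the other trapped trajectories.

In this paper we remove all such hypotheses. We show that additional trapping can displace the resonances \eqref{bt}, but on average over $h$ only towards the real axis. The same holds at all Morse critical values, and there is a version for arbitrarily degenerate maxima of potentials which are merely bounded.

The idea is to let $s=1/h$ be complex. Heuristically, a closed orbit contributes a factor $e^{isS}$, where its action $S=\oint\xi\,dx$ is positive. All these factors disappear when $\im s$ is large, and only the equilibria remain. To return to real $s$, we use that suitable sums over the resonances are subharmonic functions of $s$, so that their boundary values dominate their interior values in the mean.

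Two earlier ideas are close to this one. Ferrari and Mashhoon \cite{FeMa} computed quasinormal modes by formally continuing the bound states of an inverted barrier in a parameter. Christiansen \cite{Ch} used plurisubharmonicity in a coupling constant to count the resonances of generic potentials at high energy. Here the potential is fixed, and the complex variable is the asymptotic parameter itself.

\section{Assumptions and main results}\label{Sres}

We fix $E>0$. We write $D(a,r)$ for an open disc, $\C_+=\{\im\zeta>0\}$ and $\CD=D(E,E)$. Resonances are always repeated according to their multiplicity. For $s>0$, let
\begin{equation}\label{defZ}
Z(s)=\big\{s(z-E);\ z\in\CD\text{ is a resonance of $P$ for }h=1/s\big\}\subset\{\im\zeta\leq0\}.
\end{equation}
The resonances at distance $\CO(h)$ from $E$ are described by the accumulation set
\begin{equation*}
\CA=\bigcap_{\tau>0}\ \overline{\bigcup_{s>\tau}Z(s)} .
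\end{equation*}
We denote by $\Omega$ the connected component of $\C\setminus\CA$ which contains $\C_+$. The lower and upper densities of a set $B\subset\,]0,+\infty[$ are the lower and upper limits of $\tau^{-1}|B\cap\,]0,\tau]|$ as $\tau\to+\infty$.

If $V\in C^2$ and $c$ is a critical point, we write the eigenvalues of $V''(c)$ as $\omega_1(c)^2,\dots,\omega_n(c)^2$, with $\omega_j(c)\in[0,+\infty[\,\cup-i[0,+\infty[$. Thus $\omega_j=-i\lambda_j$ in the case \eqref{max}. Our first results use only the following assumption.

\begin{itemize}
\item[{\it (H)}] $V\in C^2(\R^n)$, and the critical points of $V$ in $V^{-1}(E)$ are non-degenerate.
\end{itemize}
These points form a finite set $\CC$, possibly empty. The harmonic approximation attaches to them the discrete set, with multiplicities,
\begin{equation}\label{defGamma}
\Gamma=\Big\{\sum_{j=1}^n\Big(\alpha_j+\frac12\Big)\omega_j(c);\ c\in\CC,\ \alpha\in\N^n\Big\}.
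\end{equation}

\begin{Th}\label{ThMain}\sl
Assume {\it (H)}.
\begin{enumerate}[i)]
\item Let $U\subset\C$ be a connected open set which meets both $\Gamma$ and $\C_+$. Then the set of $s$ such that $Z(s)\cap U\neq\emptyset$ has positive lower density. In particular $\Gamma\cap\Omega=\emptyset$: every path from a point of $\Gamma$ to $\C_+$ meets $\CA$.
\item Suppose that $E$ is a critical value. For every $\delta>0$ there is $C>0$ such that, for each $R\geq C$, the operator $P$ has at least $R^n/C$ resonances in $D(E,Rh)$, except for $1/h$ in a set of upper density at most $\delta$.
\item Let $\gamma$ be a Jordan curve contained in $\Omega$. For all $h$ small enough, $Z(1/h)$ and $\Gamma$ have the same number of points inside $\gamma$.
\end{enumerate}
\end{Th}

By {\sl i)}, a point of $\Gamma$ either is a limit of rescaled resonances or is cut off from the upper half-plane by such limits. By {\sl iii)}, a bounded cluster of resonances that can be encircled in $\Omega$ always comes from equilibria. For instance, if $\CA$ is discrete, then $\CA=\Gamma$ and $Z(1/h)$ converges to $\Gamma$ with multiplicities.

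Behind this theorem is a comparison between $Z(s)$ and $\Gamma$.

\begin{Def}\label{defadm}\sl
A function $\phi\geq0$ is admissible if, for some $\varepsilon,R>0$, it is bounded, continuous and subharmonic in $\{\im\zeta<\varepsilon\}$ and vanishes for $|\zeta|\geq R$. We extend it by $0$ to all of $\{|\zeta|\geq R\}$.

For a function $\phi\geq0$ and a set $Z$ with multiplicities, $S_N(\phi,Z)$ denotes the largest sum of values of $\phi$ over at most $N$ points of $Z$.
\end{Def}

\begin{Th}\label{ThMean}\sl
Assume {\it (H)}. For every admissible $\phi$, every $N\geq1$ and all $0<a<b$,
\begin{equation}\label{mean}
\liminf_{\tau\to+\infty}\ \frac1{(b-a)\tau}\int_{a\tau}^{b\tau}S_N\big(\phi,Z(s)\big)\,ds\ \geq\ S_N(\phi,\Gamma).
\end{equation}
\end{Th}

At the maximum of the potential we need neither {\it (H)} nor any regularity. Suppose that $E=\esssup V>0$. Let $d_1(s)\leq d_2(s)\leq\cdots$ be the distances from $E$ to the resonances in $\CD$ for $h=1/s$. We put $d_j(s)=E$ if there are fewer than $j$ of them. Let $0<\mu_1(s)\leq\mu_2(s)\leq\cdots\leq E$ be the min-max values of the inverted well
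\begin{equation}\label{well}
-\frac1{2s^2}\Delta+E-V .
\end{equation}
Those smaller than $E$ are its eigenvalues below the essential spectrum. Finally, we use the Poisson mean
\begin{equation*}
\<f\>_\tau=\frac2\pi\int_0^{+\infty}f(s)\,\frac{\tau\,ds}{\tau^2+s^2}.
\end{equation*}

\begin{Th}\label{ThMax}\sl
Let $V$ be real, bounded and compactly supported, with $E=\esssup V>0$.
\begin{enumerate}[i)]
\item For all $\tau>0$ and $N\geq1$,
\begin{equation}\label{exact}
\big\<\log(d_1\cdots d_N)\big\>_\tau\leq\log\big(\mu_1(\tau)\cdots\mu_N(\tau)\big).
\end{equation}
\item For all $\tau>0$, $N\geq1$ and $R\geq1$,
\begin{equation}\label{most}
\big|\big\{s\in[\tau/2,\tau];\ d_N(s)>R\,\mu_{2N}(s)\big\}\big|\leq\frac{4\pi}{\sqrt R}\,\tau .
\end{equation}
\item Suppose that \eqref{max} holds in some orthonormal coordinates, with $\lambda_j\geq0$, and let $\sigma=\frac12\sum\lambda_j$. For every $\varepsilon>0$, the set of $s$ such that $Z(s)$ meets $\{|\re\zeta|<\varepsilon,\ \im\zeta>-\sigma-\varepsilon\}$ has positive lower density. In particular, $\CA$ meets the segment $-i[0,\sigma]$.
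\end{enumerate}
\end{Th}

The constants in \eqref{exact} and \eqref{most} depend neither on $V$ nor on $n$. Theorem \ref{ThMain} {\sl i)}, applied to a vertical path, and Theorem \ref{ThMax} {\sl iii)} give the modified Lax--Phillips conjecture at critical energies in the following precise form.

\begin{Co}\label{CoLP}\sl
Let $V\in C^2(\R^n)$ be compactly supported, and let $c$ be a critical point with $V(c)=E>0$. Assume that $E=\max V$, or that {\it (H)} holds. Put $\zeta_c=\frac12\sum\omega_j(c)$. Then there exist $\beta\in[0,|\im\zeta_c|]$, a sequence $h_k\to0$ and resonances $z_k$ of $P$ for $h=h_k$ such that
\begin{equation*}
z_k=E+h_k\,(\re\zeta_c-i\beta)+o(h_k).
\end{equation*}
\end{Co}

In particular, \emph{every} compactly supported $C^2$ potential which is positive somewhere has resonances at distance $\CO(h)$ from its maximum along a sequence of $h$. We also obtain lower bounds at all scales.

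\begin{Co}\label{CoCount}\sl
In the setting of Theorem \ref{ThMax}, suppose that $E-V(x)\leq C_0|x|^m$ for some $m>0$. For every $\delta>0$ there is $C>0$ with the following property. If $\tau>0$ and $C\tau^{-2m/(m+2)}\leq r<E$, then $P$ has at least
\begin{equation*}
C^{-1}\,r^{\frac n2+\frac nm}\,h^{-n}
\end{equation*}
resonances in $D(E,r)$, for all $1/h\in[\tau/2,\tau]$ outside a set of measure at most $\delta\tau$.
\end{Co}

For $C^2$ potentials one can take $m=2$. This carries the lower bound of \cite{Sj97} at the maximum from fixed discs down to discs of radius $Ch$, at the price of an exceptional set of $h$. For $m>2$ one finds resonances of width $o(h)$, as in the original conjecture of Lax and Phillips.

\begin{remark}\sl
These results are sharp. If $V$ is smooth and the trapped set is a single non-degenerate maximum, then $\CA=\Gamma$ by \cite{BFRZ19}. In that case \eqref{mean} is an equality, $\beta=\frac12\sum\lambda_j$ in Corollary \ref{CoLP}, and the order $R^n$ in Theorem \ref{ThMain} {\sl ii)} is exact. Screening also occurs. For one transversal homoclinic curve, the rescaled resonances found in \cite{BFRZ18} accumulate on a horizontal line above $\Gamma$.
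\end{remark}

\begin{remark}\sl
We do not know whether the exceptional sets of $h$ can be removed. Our method gives no existence result at a regular value of $V$, and we do not treat degenerate critical values below the maximum.
\end{remark}

Section \ref{Scomplex} extends the resonances to complex $s$ and proves the subharmonicity. In Section \ref{Scrit} we locate them when $s$ is far from the real axis, and we prove Theorems \ref{ThMean} and \ref{ThMain}. Section \ref{Smax} contains the proofs of Theorem \ref{ThMax} and Corollary \ref{CoCount}. The facts we need from potential theory are collected in Appendix \ref{App}.

\section{The resonances as functions of a complex Planck constant}\label{Scomplex}

\subsection{The determinant}

For $\im k>0$, the kernel of $R_0(k)=(-\Delta-k^2)^{-1}$ is
\begin{equation*}
\frac i4\Big(\frac k{2\pi|x-y|}\Big)^{\frac n2-1}H^{(1)}_{\frac n2-1}\big(k|x-y|\big).
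\end{equation*}
In every dimension, $\chi R_0(k)\chi:L^2\to H^2$ continues holomorphically to $\C\setminus-i[0,+\infty[$. It is therefore holomorphic with values in the Schatten class of any integer order $q>n/2$. For $z\in\CD$ and $s\neq0$ with $-\pi/4<\arg s<5\pi/4$, we set
\begin{equation}\label{defF}
k=s\sqrt{2z},\qquad K(s,z)=2s^2VR_0(k)\chi,\qquad F(s,z)=\det\nolimits_q\big(I+K(s,z)\big).
\end{equation}
Here $|\arg\sqrt{2z}|<\pi/4$, and $\det_q$ is the regularized determinant. The function $F$ is holomorphic in $(s,z)$.

For $s>0$, the zeros of $F(s,\cdot)$, counted with their orders, are the resonances of $P$ in $\CD$ for $h=1/s$. This is the standard determinant characterization, see \cite[Sections 3.4 and C.4]{DyZw}. We can thus extend \eqref{defZ} to complex $s$ by
\begin{equation*}
Z(s)=\{s(z-E);\ z\in\CD,\ F(s,z)=0\}.
\end{equation*}
Since $V$ is real and the kernel of $R_0(-\bar k)$ is the conjugate of that of $R_0(k)$, we have $F(-\bar s,\bar z)=\overline{F(s,z)}$. Hence
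\begin{equation}\label{sym}
Z(-\bar s)=-\overline{Z(s)} .
\end{equation}

\begin{Lem}\label{Leig}\sl
Let $P(s)=-\frac1{2s^2}\Delta+V$, with domain $H^2(\R^n)$. If $\im k>0$, then $F(s,z)=0$ if and only if $z$ is an eigenvalue of $P(s)$. The order of an isolated zero of $F(s,\cdot)$ in this region is the algebraic multiplicity of the eigenvalue.
\end{Lem}

\begin{proof}
Put $T=2s^2VR_0(k)$. Since $(1-\chi)T=0$, we have $(T(1-\chi))^2=0$ and
\begin{equation*}
P(s)-z=\big(I+T(1-\chi)\big)\big(I+K(s,z)\big)\Big(-\frac1{2s^2}\Delta-z\Big).
\end{equation*}
The outer factors are holomorphic in $z$ and invertible. So the Fredholm families $P(s)-z$ and $I+K(s,z)$ fail to be invertible at the same points, with the same multiplicity in the sense of Gohberg and Sigal \cite{GoSi}. That multiplicity is the algebraic one for the first family, and the order of the zero of the determinant for the second.
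\end{proof}

The next lemma replaces self-adjointness when $s$ is complex.

\begin{Lem}\label{Lconf}\sl
Suppose that $F(s,z)=0$.
\begin{enumerate}[i)]
\item If $0\leq\arg s\leq\pi/2$, then $\im z\leq0$.
\item If $V\leq E$ and $0\leq\arg s\leq\pi$, then $\im\big(s(z-E)\big)\leq0$.
\end{enumerate}
In particular, $F(s,\cdot)$ does not vanish identically when $\im s\geq0$, $s\neq0$.
\end{Lem}

\begin{proof}
{\sl i)} If $\im z>0$, then $0<\arg k<3\pi/4$. By Lemma \ref{Leig} there is a normalized eigenfunction $u$, and
\begin{equation}\label{energy}
z=\frac1{2s^2}\|\nabla u\|^2+\int V|u|^2dx .
\end{equation}
Since $\im s^{-2}\leq0$, this is a contradiction.

{\sl ii)} Suppose that $\zeta=s(z-E)\in\C_+$. Then $sz=sE+\zeta\in\C_+$, and
\begin{equation*}
\arg k=\tfrac12\big(\arg s+\arg(sE+\zeta)\big)\in\,]0,\pi[ .
\end{equation*}
So \eqref{energy} holds again. It gives
\begin{equation*}
\zeta=\frac1{2s}\|\nabla u\|^2-s\int(E-V)|u|^2dx,
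\end{equation*}
and both terms have a non-positive imaginary part. This is a contradiction.

The last statement follows from {\sl i)} and the symmetry of $F$.
\end{proof}

\subsection{Subharmonicity}

The following lemma is a variant of Vesentini's theorem on the spectral radius \cite{Ve}. It involves no bound on the resolvent and no bound on the number of resonances.

\begin{Lem}\label{Lsub}\sl
Let $X\subset\overline{\C_+}\setminus\{0\}$ and $\CZ=\{(s,z)\in X\times\CD;\ F(s,z)=0\}$. Let $\psi\geq0$ be continuous and plurisubharmonic in an open neighborhood of $\CZ$. Suppose that, for some $c<E$, $\psi$ vanishes at the points of $\CZ$ where $|z-E|\geq c$. Then
\begin{equation*}
u(s)=S_N\big(\psi(s,\cdot),\{z\in\CD;\ F(s,z)=0\}\big)
\end{equation*}
is continuous on $X$ and subharmonic in the interior of $X$.
\end{Lem}

\begin{proof}
Let $s_0\in X$. Choose $c'\in\,]c,E[$ such that $F(s_0,\cdot)$ has no zero on the circle $|z-E|=c'$. For $s$ near $s_0$, only the zeros in $D(E,c')$ contribute to $u(s)$. Their number $m$ is constant, and their power sums are holomorphic in $s$, being contour integrals. Hence they are the roots of a monic polynomial whose coefficients are holomorphic in $s$. The continuity of $u$ follows.

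Outside a discrete set of $s$, these roots can be labelled locally as holomorphic functions $z_1(s),\dots,z_m(s)$. Indeed, it suffices to remove the zeros of the discriminant of the square-free part of the polynomial. There,
\begin{equation*}
u(s)=\max_{\#J\leq N}\ \sum_{j\in J}\psi\big(s,z_j(s)\big)
\end{equation*}
is a finite maximum of subharmonic functions. Isolated points are removable for continuous subharmonic functions, so $u$ is subharmonic near $s_0$ when $s_0$ is interior.
\end{proof}

\section{Morse critical values}\label{Scrit}

Throughout this section we assume {\it (H)}.

\subsection{Harmonic approximation away from the real axis}

\begin{Prop}\label{Pharm}\sl
Let $0<\theta<\pi/2$, and let $R>0$ be such that no point of $\Gamma$ has modulus $R$. As $r\to+\infty$, the set $Z(re^{i\theta})\cap D(0,R)$ converges to $\Gamma\cap D(0,R)$, with multiplicities.
\end{Prop}

Results of this type for non-self-adjoint operators are known; see \cite{HiPS,He,ArBoMi}. We give a proof which covers our situation. It starts from a subelliptic estimate, obtained by a multiplier method in the spirit of \cite{AlHe}.

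\begin{Lem}\label{Lapriori}\sl
Let $\re a>0$, and let $W\in C^2(\R^n;\R)$ have bounded second derivatives. The operator $A=-a\Delta+iW$, with domain $\{u\in L^2;\ Au\in L^2\}$, is maximal accretive. On this domain,
\begin{equation}\label{apriori}
\|\nabla u\|^2+\int\big(|W|+|\nabla W|^{2/3}\big)|u|^2dy\leq C\big(\|Au\|+\|u\|\big)^2,
\end{equation}
where $C$ depends only on $a$, $n$ and $\|W''\|_\infty$.
\end{Lem}

\begin{proof}
A function $u$ in the domain belongs to $H^2_{\rm loc}$. Let $\chi_\rho=\chi_1(\cdot/\rho)$, with $\chi_1\in C_0^\infty$ real and equal to $1$ near $0$. Computing $\re\<Au,\chi_\rho^2u\>$, we see that $\|\chi_\rho\nabla u\|$ is bounded as $\rho\to\infty$. Thus $\nabla u\in L^2$, and $\chi_\rho u\to u$ in the graph norm. So the compactly supported functions of $H^2$ form a core, and
\begin{equation}\label{accr}
\re\<Au,u\>=\re a\,\|\nabla u\|^2 .
\end{equation}
The adjoint of $A$ is then $-\bar a\Delta-iW$ with its maximal domain, which is accretive for the same reason. Hence $A$ is maximal accretive.

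By Fatou's lemma, it is enough to prove \eqref{apriori} for $u$ in the core. Put $\CN=\|Au\|+\|u\|$, so that $\|\nabla u\|\leq C\CN$ by \eqref{accr}. Define
\begin{equation*}
m=\big(1+|\nabla W|^2\big)^{1/3},\qquad f=\tanh(W/m),\qquad Y=\|m^{1/2}u\| .
\end{equation*}
We have $|\nabla W|\leq m^{3/2}$ and $|\nabla m|\leq Cm^{-1/2}$. Since $(1-f^2)|W|/m\leq1$,
\begin{equation}\label{gradf}
\nabla f=(1-f^2)\frac{\nabla W}m+\CO(m^{-3/2})=\CO(m^{1/2}).
\end{equation}
The identity
\begin{equation*}
\im\<Au,fu\>=\int Wf|u|^2dy+\im\Big(a\int\big(f|\nabla u|^2+\bar u\,\nabla u\cdot\nabla f\big)dy\Big)
\end{equation*}
therefore gives
\begin{equation}\label{Wf}
\int Wf|u|^2dy\leq C\CN^2+C\CN Y .
\end{equation}

Next consider the vector field $G=f\,\nabla W/m$. It satisfies $|G|\leq m^{1/2}$. By \eqref{gradf} and $|\nabla W|^2=m^3-1$, we also have $\dive G=m(1-f^2)+\CO(1)$. An integration by parts gives $\int(\dive G)|u|^2dy\leq2Y\|\nabla u\|$. As $mf^2\leq Wf$, we deduce from \eqref{Wf} that
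\begin{equation*}
Y^2\leq\int Wf|u|^2dy+C\CN^2+C\CN Y\leq C\CN^2+C\CN Y .
\end{equation*}
Hence $Y\leq C\CN$. Together with \eqref{Wf} and the inequality $|W|\leq Wf+m$, this proves \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pharm}]
Let $s=re^{i\theta}$. For $\zeta=s(z-E)$ bounded, $\arg k=\theta+\CO(1/r)$. By Lemma \ref{Leig}, for large $r$ the points of $Z(s)$ in $D(0,R)$ are the eigenvalues of $s(P(s)-E)$ in that disc. After the dilation $y=\sqrt r\,x$, the operator $ie^{-i\theta}s(P(s)-E)$ becomes
\begin{equation*}
A_r=-a\Delta+iW_r,\qquad a=\tfrac i2e^{-2i\theta},\qquad W_r(y)=r\big(V(y/\sqrt r)-E\big).
\end{equation*}
Here $\re a=\frac12\sin2\theta>0$, and $\|W_r''\|_\infty$ does not depend on $r$. We must show that the spectrum of $A_r$ converges locally to $ie^{-i\theta}\Gamma$.

\smallskip
\emph{The limit operator.} For $c\in\CC$, let $A_c=-a\Delta+\frac i2\<V''(c)y,y\>$ with its maximal domain. It has compact resolvent by Lemma \ref{Lapriori}, because $V''(c)$ is invertible. In suitable orthonormal coordinates,
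\begin{equation*}
A_c=a\sum_{j=1}^n\big(-\partial_j^2+b_j^2y_j^2\big),\qquad b_j=e^{i\theta}\omega_j(c),\qquad\re b_j>0 .
\end{equation*}
With $H_\ell$ the Hermite polynomials, the functions $e_\alpha=\prod_jH_{\alpha_j}(\sqrt{b_j}\,y_j)\,e^{-b_jy_j^2/2}$ are eigenfunctions of $A_c$. Their eigenvalues are $ie^{-i\theta}\sum_j(\alpha_j+\frac12)\omega_j(c)$. They form a basis of the space of polynomials multiplied by $e_0$, which is dense in $L^2$. The Riesz projector of $A_c$ at a point $w$ fixes the $e_\alpha$ with eigenvalue $w$ and annihilates the others. By density, its range is spanned by the former.

Consequently, the spectrum of $A_\infty=\bigoplus_{c\in\CC}A_c$ on $\CH=\bigoplus_{c\in\CC}L^2(\R^n)$ is $ie^{-i\theta}\Gamma$, with algebraic multiplicities. If $\CC$ is empty, then $\CH=\{0\}$.

\smallskip
\emph{Convergence of the resolvents.} Put $B_r=(A_r+1)^{-1}$ and $B_\infty=(A_\infty+1)^{-1}$. Define $J_r:\CH\to L^2(\R^n)$ by
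\begin{equation*}
J_r\big((f_c)_c\big)=\sum_{c\in\CC}\big(1_{|y|<r^{1/4}}f_c\big)(\cdot-\sqrt r\,c).
\end{equation*}
For large $r$ we have $\|J_r\|\leq1$, and $J_r^*J_r\to I$ strongly. We claim that
\begin{equation}\label{nrc}
\|B_r-J_rB_\infty J_r^*\|\longrightarrow0 .
\end{equation}
By {\it (H)}, and since $V=0\neq E$ near infinity, $|V-E|+|\nabla V|\geq C^{-1}\min(1,\dist(x,\CC))$. Hence, for $r\geq1$,
\begin{equation*}
|W_r|+|\nabla W_r|\geq C^{-1}\min\big(\sqrt r,\dist(y,\sqrt r\,\CC)\big).
\end{equation*}
Let $r\to\infty$ along a sequence, let $\|f_r\|=1$, and put $u_r=B_rf_r$. By Lemma \ref{Lapriori}, $u_r$ is bounded in $H^1$ and
\begin{equation}\label{tight}
\int_{\dist(y,\sqrt r\,\CC)\geq\rho}|u_r|^2dy\leq C\min(\sqrt r,\rho)^{-2/3}.
\end{equation}
After extracting a subsequence, we may suppose that, for each $c\in\CC$, $f_r(\cdot+\sqrt r\,c)\to f_c$ weakly in $L^2$, and $u_r(\cdot+\sqrt r\,c)\to u_c$ weakly in $H^1$ and strongly in $L^2_{\rm loc}$.

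Since $W_r(y+\sqrt r\,c)\to\frac12\<V''(c)y,y\>$ locally uniformly, we get $(A_c+1)u_c=f_c$. In other words, $u=(u_c)$ and $f=(f_c)$ satisfy $u=B_\infty f$. By \eqref{tight}, $\|u_r-J_ru\|\to0$. On the other hand, $J_r^*f_r\to f$ weakly and $B_\infty$ is compact, so $B_\infty J_r^*f_r\to u$ in norm. Thus $\|B_rf_r-J_rB_\infty J_r^*f_r\|\to0$ along the subsequence, which proves \eqref{nrc}.

\smallskip
\emph{Convergence of the spectra.} The operators $J_rB_\infty J_r^*$ and $B_r'=B_\infty J_r^*J_r$ have the same non-zero eigenvalues, with the same algebraic multiplicities. By compactness, $B_r'\to B_\infty$ in norm. Moreover,
\begin{equation*}
(\mu-J_rB_\infty J_r^*)^{-1}=\mu^{-1}\big(I+J_r(\mu-B_r')^{-1}B_\infty J_r^*\big).
\end{equation*}
This is bounded for large $r$, uniformly for $\mu$ in any compact set which avoids $0$ and the spectrum of $B_\infty$. By \eqref{nrc}, such a set contains no spectrum of $B_r$ for large $r$. Furthermore, on a small circle around a non-zero eigenvalue of $B_\infty$, the Riesz projectors of $B_r$ and of $J_rB_\infty J_r^*$ differ by $o(1)$. They therefore have the same rank, which is that of the projector of $B_\infty$. The proposition follows through the map $\mu=(w+1)^{-1}$.
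\end{proof}

\subsection{Proof of Theorem \ref{ThMean}}\label{Smean}

Let $\phi$ be admissible, with constants $\varepsilon$ and $R$. Choose $\theta_0\in\,]0,\pi/2[$ such that $R\sin\theta_0<\varepsilon$, and let
\begin{equation*}
\Sigma=\{s;\ 0\leq\arg s\leq\theta_0,\ |s|\geq2R/E\}.
\end{equation*}
Suppose that $s\in\Sigma$, $\zeta=s(z-E)\in Z(s)$ and $|\zeta|\leq R$. By Lemma \ref{Lconf} {\sl i)},
\begin{equation*}
\im\zeta\leq\im s\,\re(z-E)\leq R\sin\theta_0<\varepsilon .
\end{equation*}
Thus $Z(s)$ lies in the open set $\{\im\zeta<\varepsilon\}\cup\{|\zeta|>R\}$, where $\phi$ is subharmonic. Lemma \ref{Lsub} applies to $\psi(s,z)=\phi(s(z-E))$, with $c=E/2$. It shows that
\begin{equation*}
u(s)=S_N\big(\phi,Z(s)\big)
\end{equation*}
is continuous on $\Sigma$ and subharmonic in its interior. Also, $0\leq u\leq M:=N\sup\phi$. By Proposition \ref{Pharm},
\begin{equation}\label{interior}
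\lim_{r\to+\infty}u(re^{i\theta})=S_N(\phi,\Gamma)\qquad\text{for }0<\theta\leq\theta_0 .
\end{equation}

Let $t\in[a,b]$ and $0<y<a\sin\theta_0$. For large $\tau$, uniformly in $t$, the upper half-disc with center $\tau t$ and radius $\tau a\sin\theta_0$ is contained in $\Sigma$. Put $v_\tau(x)=u(\tau x)$ for $x\geq a(1-\sin\theta_0)$, and $v_\tau(x)=0$ otherwise. With $p_y(x)=\pi^{-1}y/(x^2+y^2)$, Lemma \ref{LPoisson} gives
\begin{equation*}
u\big(\tau(t+iy)\big)\leq(p_y*v_\tau)(t)+\frac{2My}{a\sin\theta_0}.
\end{equation*}
We integrate over $t\in[a,b]$ and let $\tau\to+\infty$. By \eqref{interior} and dominated convergence,
\begin{equation*}
(b-a)\,S_N(\phi,\Gamma)\leq\liminf_{\tau\to+\infty}\int_a^bv_\tau(x)\,dx+M\big\|p_y*1_{[a,b]}-1_{[a,b]}\big\|_{L^1}+\frac{2M(b-a)y}{a\sin\theta_0}.
\end{equation*}
The last two terms tend to $0$ with $y$, and \eqref{mean} follows.\qed

\subsection{Proof of Theorem \ref{ThMain}}

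An asymptotic bound on the proportion of a set in $[\tau,2\tau]$ gives the same bound on its density, by summation over dyadic intervals. So we use Theorem \ref{ThMean} with $a=1$ and $b=2$.

\smallskip
{\sl i)} Pick $\zeta_*\in U\cap\Gamma$ and $\zeta_0\in U\cap\C_+$. Let $U'\Subset U$ be a smooth bounded domain containing both points. Let $\phi$ be its Green function with pole at $\zeta_0$, extended by $0$. This function is admissible (see Appendix \ref{App}), and $\phi(\zeta_*)>0$.

Put $M=\max_{\im\zeta\leq0}\phi$. For $s>0$, $S_1(\phi,Z(s))$ is at most $M$, and it vanishes unless $Z(s)$ meets $U$. By \eqref{mean} with $N=1$, the set of $s$ for which $Z(s)$ meets $U$ has lower density at least $\phi(\zeta_*)/M$.

If some $\zeta_*\in\Gamma$ belonged to $\Omega$, we could choose $U\Subset\Omega$. Then $Z(s)\cap U$ would be empty for all large $s$, by the definition of $\CA$. This contradicts what we have just proved.

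\smallskip
{\sl ii)} Let $\eta=\delta/3$ and
\begin{equation*}
\phi(\zeta)=\log^+\frac R{|\zeta-iR/2|},
\end{equation*}
which is admissible. On $\{\im\zeta\leq0\}$ we have $\phi\leq\log2$, and $\phi=0$ for $|\zeta|\geq R$. If moreover $|\zeta|\leq\eta R/2$, then $\phi(\zeta)\geq\log2-\eta$.

Let $N$ be the number of points of $\Gamma$ with $|\zeta|\leq\eta R/2$. Since $\CC\neq\emptyset$, we have $N\geq2R^n/C$ for $R\geq C$, where $C$ depends on $V$, $E$ and $\delta$. Also, $S_N(\phi,\Gamma)\geq N(\log2-\eta)$.

For every $s>0$, $S_N(\phi,Z(s))\leq N\log2$. This improves to $\frac N2\log2$ on the set $B$ of those $s$ for which $Z(s)$ has fewer than $N/2$ points in $D(0,R)$. Hence \eqref{mean} yields
\begin{equation*}
\limsup_{\tau\to+\infty}\frac{|B\cap[\tau,2\tau]|}\tau\leq\frac{2\eta}{\log2}\leq\delta .
\end{equation*}

\smallskip
{\sl iii)} Choose $\varepsilon>0$ such that $\gamma\subset\{\im\zeta<\varepsilon\}$, and let $\zeta_0=2i\varepsilon$. Let $U'\Subset\Omega$ be a smooth bounded domain containing $\gamma$ and $\zeta_0$, and let $\phi$ be its Green function with pole at $\zeta_0$. It is admissible with this $\varepsilon$, and $\phi\geq c_0>0$ on $\gamma$. We take $\theta_0$, $\Sigma$, $M$ and $u$ as in Section \ref{Smean}, with $N=1$.

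The compact set $\overline{U'}$ does not meet $\CA$, and by {\sl i)} it does not meet $\Gamma$. Using Proposition \ref{Pharm}, we find $r_0\geq2R/E$ such that
\begin{equation*}
u(r)=u(re^{i\theta_0})=0\qquad\text{for all }r\geq r_0 .
\end{equation*}
We apply Lemma \ref{LPoisson} in the variable $s^{\pi/\theta_0}$, and let the outer radius tend to infinity. This gives
\begin{equation*}
u(s)\leq2M\,(r_0/|s|)^{\pi/\theta_0}\qquad\text{for }s\in\Sigma,\ |s|>r_0 .
\end{equation*}
So $u(s)<c_0$ when $s\in\Sigma$ is large, and then $Z(s)\cap\gamma=\emptyset$. By Hurwitz's theorem, the number of zeros of $\zeta\mapsto F(s,E+\zeta/s)$ inside $\gamma$ is therefore constant along the arc from $s=r$ to $s=re^{i\theta_0}$, for large $r$. At the second endpoint it equals the number of points of $\Gamma$ inside $\gamma$, by Proposition \ref{Pharm}.\qed

\section{The maximum of the potential}\label{Smax}

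In this section $V$ is only bounded, and $E=\esssup V>0$.

\subsection{Comparison with the inverted well}

By Lemma \ref{Lconf} {\sl ii)}, we can now work in the whole half-plane $\im s\geq0$. On the imaginary axis the problem is self-adjoint, since $E-P(i\tau)$ is the operator \eqref{well} at $s=\tau$. For $s=i\tau$ and $z\in\,]0,E]$ we have $\im k>0$. Lemma \ref{Leig} thus shows that, with multiplicities,
\begin{equation}\label{imag}
-i\tau\mu_j(\tau)\in Z(i\tau)\qquad\text{whenever }\mu_j(\tau)<E .
\end{equation}

\begin{Prop}\label{Pwell}\sl
Let $0<c<E$, $L>0$ and $N\geq1$. For $s>0$, let $u(s)=S_N(\phi_s,Z(s))$, where
\begin{equation*}
\phi_s(\zeta)=\log^+\frac{c|s|}{|\zeta-iL|}.
\end{equation*}
Then, for all $\tau>0$,
\begin{equation}\label{wellineq}
\sum_{j=1}^N\log^+\frac{c\tau}{L+\tau\mu_j(\tau)}\leq\<u\>_\tau .
\end{equation}
\end{Prop}

\begin{proof}
We define $u$ by the same formula on $X=\overline{\C_+}\setminus\{0\}$. For $s\in X$ and $\zeta=s(z-E)\in Z(s)$, Lemma \ref{Lconf} {\sl ii)} gives $|\zeta-iL|\geq\max(L,|\zeta|)$. Hence
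\begin{equation}\label{twobounds}
\phi_s(\zeta)\leq\log^+\frac{c|s|}L\qquad\text{and}\qquad\phi_s(\zeta)\leq\log^+\frac c{|z-E|}.
\end{equation}
The function $\psi(s,z)=\phi_s(s(z-E))$ is continuous and plurisubharmonic where $s(z-E)\neq iL$. By the second bound in \eqref{twobounds}, Lemma \ref{Lsub} applies to it. By the first bound, $u$ vanishes near $0$ and $u(s)\leq N\log^+(c|s|/L)$. Finally, $u$ is even on $\R$ by \eqref{sym}.

Lemma \ref{LPoisson}, with $r_1=0$ and $r_2\to\infty$, now gives $u(i\tau)\leq\<u\>_\tau$. By \eqref{imag}, $u(i\tau)$ is at least the left-hand side of \eqref{wellineq}, in which the terms with $\mu_j(\tau)=E$ are zero.
\end{proof}

\subsection{Proof of Theorem \ref{ThMax}}

{\sl i)} By \eqref{twobounds}, $u(s)\leq\sum_{j\leq N}\log(E/d_j(s))$ for $s>0$. We insert this in \eqref{wellineq}, and let $L\to0$ and $c\to E$. Since $\<1\>_\tau=1$, we obtain \eqref{exact}.

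\smallskip
{\sl ii)} The bound is trivial for $R<30$, so let $R\geq30$. Put $\mu=\mu_{2N}(\tau)$. The function $\mu_{2N}$ is non-increasing. So the set in \eqref{most} is contained in
\begin{equation*}
B=\{s\in[\tau/2,\tau];\ d_N(s)>R\mu\},
\end{equation*}
which is empty if $R\mu\geq E$. Otherwise, we apply Proposition \ref{Pwell} with $2N$ in place of $N$, and with $c=R\mu$ and $L=\sqrt R\,\tau\mu$. This gives
\begin{equation}\label{low}
\<u\>_\tau\geq2N\log\frac R{\sqrt R+1}\geq2N\big(\log\sqrt R-R^{-1/2}\big).
\end{equation}
Let $\ell(s)=\log^+(\sqrt R\,s/\tau)$. By \eqref{twobounds}, $u\leq2N\ell$ on $]0,+\infty[$. On $B$ we even have $u\leq N\ell$, because fewer than $N$ resonances contribute. Since $\<\log(s/\tau)\>_\tau=0$,
\begin{equation*}
\<\ell\>_\tau=\log\sqrt R+\Big\<\log^+\frac\tau{\sqrt R\,s}\Big\>_\tau\leq\log\sqrt R+\frac2\pi R^{-1/2}.
\end{equation*}
Comparing with \eqref{low}, we find
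\begin{equation*}
\<\ell\,1_B\>_\tau\leq2\Big(1+\frac2\pi\Big)R^{-1/2}\leq4R^{-1/2}.
\end{equation*}
On $[\tau/2,\tau]$ we have $\ell\geq\log(\sqrt R/2)\geq1$, and the density of the Poisson mean is at least $1/(\pi\tau)$. This proves \eqref{most}.

\smallskip
{\sl iii)} We test \eqref{well} on the functions $f(\sqrt s\,x)$, with $f\in C_0^\infty(\R^n)$. The bottom of the spectrum of $\frac12(-\Delta+\sum\lambda_j^2y_j^2)$ is $\sigma$, also when some $\lambda_j$ vanish. Hence \eqref{max} gives
\begin{equation*}
\limsup_{\tau\to+\infty}\tau\mu_1(\tau)\leq\sigma .
\end{equation*}
By \eqref{imag}, $Z(i\tau)$ meets $-i[0,\sigma+\varepsilon/2]$ for all large $\tau$.

Let $\phi$ be the Green function, with pole at $i$, of the rectangle
\begin{equation*}
U=\{|\re\zeta|<\varepsilon,\ -\sigma-\varepsilon<\im\zeta<2\}.
\end{equation*}
It satisfies $\phi(-\bar\zeta)=\phi(\zeta)$, and $\phi\geq c_0>0$ on $-i[0,\sigma+\varepsilon/2]$. Choose $R$ with $U\subset D(0,R)$, and put $r_1=2R/E$ and $M=\max_{\im\zeta\leq0}\phi$. By Lemmas \ref{Lconf} {\sl ii)} and \ref{Lsub}, $u(s)=S_1(\phi,Z(s))$ is continuous on $\{\im s\geq0,\ |s|\geq r_1\}$ and subharmonic in its interior. It is bounded by $M$, and it is even on the real axis by \eqref{sym}.

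Let $B$ be the set of $s>0$ such that $Z(s)$ meets $U$. For large $\tau$ and any $T>0$, Lemma \ref{LPoisson} gives
\begin{equation*}
c_0\leq u(i\tau)\leq M\<1_B\>_\tau+\frac{2Mr_1}\tau\leq\frac{2M}\pi\Big(\frac{|B\cap\,]0,T\tau]|}\tau+\frac1T\Big)+\frac{2Mr_1}\tau .
\end{equation*}
Taking $T$ large, we see that $B$ has positive lower density. In particular, $\CA$ meets $\overline U\cap\{\im\zeta\leq0\}$ for every $\varepsilon>0$. Since $\CA$ is closed, it meets $-i[0,\sigma]$.\qed

\subsection{Proof of Corollary \ref{CoCount}}

We test \eqref{well} on the first $j$ Dirichlet eigenfunctions of a cube of side $\rho$ centered at $0$. This gives $\mu_j(s)\leq C_1(s^{-2}\rho^{-2}j^{2/n}+\rho^m)$. Optimizing in $\rho$,
\begin{equation*}
\mu_j(s)\leq C_2\big(j^{1/n}/s\big)^{\frac{2m}{m+2}} .
\end{equation*}
Choose $R\geq1$ with $4\pi R^{-1/2}\leq\delta$. Let $N$ be the largest integer such that
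\begin{equation*}
R\,C_2\big(2(2N)^{1/n}/\tau\big)^{\frac{2m}{m+2}}<r .
\end{equation*}
If $C$ is large enough, then $N\geq1$ and $N\geq C^{-1}r^{\frac n2+\frac nm}\tau^n$. By \eqref{most}, $d_N(s)<r<E$ for all $s\in[\tau/2,\tau]$ outside a set of measure at most $\delta\tau$. For these $s$ there are at least $N$ resonances in $D(E,r)$. Since $\tau\geq s=1/h$, the corollary follows.\qed

\appendix
\section{Elements of potential theory}\label{App}

We refer to \cite{Ra} for the classical facts used here.

\subsection{Green functions}

If $U\subset\C$ is a connected open set, every compact subset of $U$ lies in a smooth bounded domain $U'\Subset U$. Let $U'$ be such a domain, or a rectangle, and let $\zeta_0\in U'$. The Green function of $U'$ with pole $\zeta_0$ is positive and harmonic in $U'\setminus\{\zeta_0\}$, and it tends to $0$ at the boundary. Its extension by $0$ is thus continuous and subharmonic in $\C\setminus\{\zeta_0\}$. If $\zeta_0\in\C_+$, it is admissible in the sense of Definition \ref{defadm}, with any $\varepsilon\in\,]0,\im\zeta_0[$.

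\subsection{A Poisson inequality}

The next lemma is also used after a real translation of the variable.

\begin{Lem}\label{LPoisson}\sl
Let $0\leq r_1<r_2$ and $G=\{s\in\C_+;\ r_1<|s|<r_2\}$. Let $u$ be continuous on $\overline G$ and subharmonic in $G$, with $0\leq u\leq M$. Then, for $s\in G$,
\begin{equation*}
u(s)\leq\frac1\pi\int_{r_1<|x|<r_2}\frac{\im s}{|s-x|^2}\,u(x)\,dx+2M\Big(\frac{r_1}{|s|}+\frac{|s|}{r_2}\Big).
\end{equation*}
\end{Lem}

\begin{proof}
Let $w_0$ be the integral term, and let
\begin{equation*}
w_1(s)=\frac2\pi\arg\frac{s-r_1}{s+r_1},\qquad w_2(s)=\frac2\pi\arg\frac{r_2+s}{r_2-s}.
\end{equation*}
These three functions are bounded, non-negative and harmonic in $G$. The function $w_0$ has the boundary values $u$ on the real part of $\partial G$. When $r_j>0$, $w_j$ equals $1$ on the half-circle $|s|=r_j$. So $u-w_0-M(w_1+w_2)$ is bounded and subharmonic, and its upper limit is non-positive at all but finitely many boundary points. By the maximum principle, it is non-positive in $G$. It remains to note that $w_1(s)\leq\frac4\pi\arctan(r_1/|s|)$ and $w_2(s)\leq\frac4\pi\arctan(|s|/r_2)$.
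\end{proof}

\end{document}
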